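\documentclass{amsart}
\usepackage{amssymb, amsmath, amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{Segal's theorem for flag varieties in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of holomorphic maps of multidegree $(d_i)$ from a compact Riemann surface of genus $g$ to a flag variety $G/P$ has the same homotopy groups as the space of continuous maps, up to dimension $\min d_i-(g+4)(\dim G+\dim G/P)$. When this number is nonnegative, the space is irreducible and normal. Examples show that a threshold of order $g\dim G$ is necessary for irreducibility.
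\end{abstract}
\maketitle

\section{Introduction}

A rational function of degree $d$ is a holomorphic map $\mathbb{P}^1\to\mathbb{P}^1$. Segal \cite{Segal} discovered that the space of such functions approximates the space of all continuous maps of degree $d$, in homotopy up to dimension $d$. We consider the same comparison when the source is a compact Riemann surface $C$ of any genus $g$ and the target is a flag variety $X=G/P$. Here $G$ is a simply connected complex simple group and $P$ is a proper parabolic subgroup.

The homotopy class of a map $C\to X$ is given by its \textit{degree} $d=(d_i)$, the list of its degrees with respect to the Schubert divisors. We put $\delta(d)=\min_i d_i$, and write $c(d)$ for the anticanonical degree. Let $\Hol_d(C,X)$ be the scheme of holomorphic maps of degree $d$, with its classical topology, and let $\Map_d(C,X)$ be the space of continuous ones. An asterisk indicates maps preserving base points.

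\bigskip
\noindent\textbf{Main Theorem. }{\itshape Put $b=(g+4)(\dim G+\dim X)$, and suppose $\delta(d)\geq b$.
\begin{enumerate}
\item For $0\leq q\leq \delta(d)-b$, both inclusions
\[
\Hol_d(C,X)\subset \Map_d(C,X),\qquad \Hol^*_d(C,X)\subset \Map^*_d(C,X)
\]
induce isomorphisms on $\pi_q$.
\item $\Hol_d(C,X)$ is an irreducible, normal, local complete intersection of dimension $c(d)+(1-g)\dim X$.
\end{enumerate}
}

\noindent In particular, the inclusions are isomorphisms on integral homology below degree $\delta(d)-b$. The curve $C$ is arbitrary, and no inequalities among the $d_i$ are assumed.

As a statement about all flag varieties, the theorem is sharp in two respects. The coefficient $1$ of $\delta(d)$ cannot be increased, as the case $C=X=\mathbb{P}^1$ shows. The order $g\dim G$ of $b$ cannot be lowered in (2): in Theorem \ref{thmreducible} we find, for every $C$ of positive genus, reducible spaces of maps with $\delta(d)$ close to $\frac18 g\dim G$.

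Part (1) has a long history. In positive genus, Segal treated maps to projective spaces in homology, with the range $d-2g$ for $\mathbb{P}^1$, and left the homotopy version open. His results were extended to certain flag manifolds by Guest \cite{Guest}, and to Grassmannians by Kirwan \cite{Kirwan} and by Mann and Milgram \cite{MM}. All flag varieties were covered in genus zero by Boyer, Hurtubise, Mann and Milgram \cite{BHMM}, and in arbitrary genus by Hurtubise \cite{Hurt}. The last paper is the closest to ours. It concerns homology, and the general ranges in \cite{BHMM} and \cite{Hurt} grow like a proper fraction of $\delta(d)$. As far as we know, neither the homotopy statement in positive genus nor the coefficient $1$ was available for general $G/P$. A conjectural framework for other targets was proposed by Cohen, Jones and Segal \cite{CJS}.

Part (2) also began in genus zero, where irreducibility holds in every effective degree by the work of Thomsen \cite{Thomsen} and of Kim and Pandharipande \cite{KP}. For elliptic curves, explicit thresholds were found by Brugui\`eres \cite{Brug} for Grassmannians, and by Pasquier and Perrin \cite{PP} for minuscule varieties, odd quadrics and most adjoint varieties. Their thresholds are at most linear in the rank of $G$. Part (2) gives an explicit threshold for all the remaining cases, and Theorem \ref{thmreducible} shows that linear growth in the rank already fails for two-step flag varieties.

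Our proof regards a map as a section of $E/P$, where $E$ is the trivial $G$-bundle on $C$, and lets $E$ vary. We show that Drinfeld's compactification of the space of sections \cite{BG} varies locally trivially with $E$, away from a subset whose codimension is at least $\delta(d)$ minus a constant. A related local acyclicity theorem, at sufficiently antidominant points, is due to Campbell \cite{Campbell}. By the Lefschetz theorem, the low homotopy groups of the space of sections are then constant on an open set of bundles. A modification of $E$ at one point changes the degree by a simple coroot, so these groups do not depend on the degree either. For very large degrees they can be read off from the description of moduli stacks of bundles by Atiyah and Bott \cite{AB}.

Section 2 contains the notation, the known results that we use, and a topological criterion. Part (1) is proved in section 3. Part (2) and the examples are in section 4.

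\section{Preliminary results}

\subsection{Notations}\label{secnot}

Fix a maximal torus and a Borel subgroup $T\subset B\subset P$, and let $L\supset T$ be the Levi subgroup of $P$. Let $R^+$ be the set of positive roots, $R_L$ the root system of $L$, and $\theta$ the highest root. We write $\alpha_i$, $\omega_i$ for the simple roots and fundamental weights, and $\rho=\sum\omega_i$. Let $w_0$ and $w_P$ be the longest elements of the Weyl groups of $G$ and $L$. Put $I=\{i\mid \alpha_i\notin R_L\}$ and $n=\dim X$. Degrees are elements of $\mathbb{Z}^I$, with standard basis $\{\epsilon_i\}$, and
\begin{equation}\label{eqc}
c(\epsilon_i)=\langle\rho+w_P\rho,\alpha_i^\vee\rangle\geq2 .
\end{equation}
Around $x_0=P/P$ we use the $T$-stable affine chart
\[
(x_\alpha)_{\alpha\in R^+\setminus R_L}\longmapsto \exp\Big(\sum x_\alpha e_{-\alpha}\Big)x_0 .
\]
Let $V_i$ be the irreducible $G$-module of highest weight $\omega_i$, so that $X\subset\prod_{i\in I}\mathbb{P}(V_i)$.

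Let $E$ be a $G$-bundle on $C$. A \textit{quasi-section} $f$ of $E/P$ of degree $d$ is a collection of invertible subsheaves $\mathcal{L}_i\subset E\times^GV_i$ of degrees $-d_i$ ($i\in I$) which defines a section of $E/P$ over the generic point of $C$. Quasi-sections form a projective scheme $Q_d(E)$, and the same construction applies to families of bundles. By saturating the $\mathcal{L}_i$, we may view $f$ as a section $\bar f$ of some degree $d-\nu$ together with effective \textit{defect divisors} of degrees $\nu_i$. Put $|\nu|=\sum\nu_i$. Sections are the quasi-sections with $\nu=0$. We denote by $\mathcal{T}_f$ the pullback by $\bar f$ of the vertical tangent bundle of $E/P$.

Fix $p\in C$ and a local coordinate $z$ at $p$. A \textit{level structure} $\tau$ on $E$ is a trivialization over the divisor $4p$. In the chart above, the jets modulo $z^4$ of maps sending $p$ to $x_0$ form the vector space
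\[
A=\bigoplus_{\alpha\in R^+\setminus R_L}z\mathbb{C}[z]/(z^4).
\]
For a linear subspace $J\subset A$, let $M_d^J(E,\tau)$ be the scheme of sections of degree $d$ whose jet lies in $J$. Its expected dimension is
\[
e_J=c(d)-(g+3)n+\dim J .
\]
Thus $M_d^*(E,\tau):=M_d^A(E,\tau)$ consists of the sections with value $x_0$ at $p$. We write $\Gamma^*_d(E,\tau)$ for the corresponding space of continuous sections.

A map is called a \textit{$k$-equivalence} if it is bijective on $\pi_q$ for $0\leq q\leq k$ and all base points. These maps satisfy the two-out-of-three property, and every $(k+1)$-connected map is one. We put $\dim\emptyset=-1$.

\subsection{Preliminaries}

We shall use four known results. The first is the Lefschetz theorem for quasi-projective varieties.

\begin{prop}[Part II, section 1.2 of \cite{GM}]\label{proplef}
Let $Y\subset\mathbb{P}^m$ be a locally closed local complete intersection of pure dimension $e$, and let $\Lambda$ be a linear subspace of codimension $r$. Suppose that, near $\Lambda$, the set $Y$ is a union of strata of a Whitney stratified closed subvariety whose strata are transverse to $\Lambda$. Then $(Y,Y\cap\Lambda)$ is $(e-r)$-connected.
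\end{prop}

A \textit{microfibration} is a map for which every homotopy lifting problem for a disc can be solved over a sufficiently short time interval.

\begin{prop}[Proposition 2.6 of \cite{GRW}]\label{propmicro}
A microfibration with $k$-connected fibers is $(k+1)$-connected.
\end{prop}

For a connected linear algebraic group $H$, let $\Bun_H$ be the smooth stack of $H$-bundles on $C$. The stack $\Bun_P^d$ classifies pairs of a $G$-bundle $E$ and a section of $E/P$ of degree $d$, and $\Bun_L^d$ denotes its image in $\Bun_L$.

\begin{prop}[See \cite{AB} and \cite{BG}]\label{propbun}${}$
\begin{enumerate}
\item The stack of $H$-bundles trivialized at $p$ has the homotopy type of $\Map^*(C,BH)$, naturally in $H$.
\item If $H$ is reductive, each component of $\Bun_H$ has open substacks of finite type with complements of arbitrarily large codimension. They are quotients of smooth quasi-projective varieties by linearized actions of general linear groups.
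\item $\Bun_G$ is irreducible, $\Bun_P\to\Bun_L$ is smooth, and
\[
\dim\Bun_P^d=\dim\Bun_G+c(d)+(1-g)n.
\]
\end{enumerate}
\end{prop}

Let $w=s_{i_1}\cdots s_{i_\ell}$ be a reduced expression, and let $\Sigma_w\to G/B$ be the associated Bott--Samelson variety. The complement of its open $B$-orbit is a union of divisors $D_1,\ldots,D_\ell$. The roots $\beta_j=s_{i_\ell}\cdots s_{i_{j+1}}(\alpha_{i_j})$ are the positive roots made negative by $w$. For a weight $\chi$, let $\mathcal{O}(\chi)$ be the line bundle pulled back from $G/B$, with the convention that it is nef for dominant $\chi$.

\begin{prop}[See e.g. Chapter 2 of \cite{BK}]\label{propBS}
On $\Sigma_w$ we have
\[
c_1(\mathcal{O}(\chi))=\sum_j\langle\chi,\beta_j^\vee\rangle D_j,\qquad
-K_{\Sigma_w}=c_1(\mathcal{O}(\rho))+\sum_jD_j .
\]
\end{prop}

\subsection{A fibration criterion}

The next lemma allows us to treat certain non-proper families as fibrations in a range of dimensions.

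\begin{lemma}\label{lemfib}
Let $k\geq0$, and let $Q\to S$ be a projective morphism to a smooth variety. Let $Y\subset Q$ be locally closed, let $Z\subset Q$ be closed, and put $Y^\circ=Y\setminus Z$. Assume:
\begin{enumerate}
\item[(a)] $Y^\circ\to S$ is smooth, and every $Y_s$ is a local complete intersection of pure dimension $e$;
\item[(b)] near each point of $Q\setminus Z$, the pair $(Q,Y)$ is analytically a product over $S$;
\item[(c)] $\dim Z_s\leq e-k-2$ for all $s$.
\end{enumerate}
Then the following maps are $k$-equivalences:
\begin{enumerate}
\item $Y_s^\circ\to Y_s$;
\item $Y^\circ_s\to Y^\circ_O$, for every sufficiently small contractible open set $O\subset S$ and every $s\in O$;
\item the map from $Y_s^\circ$ to the homotopy fiber of $Y^\circ\to S$ at $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $(Q,Y)$ its canonical Whitney stratification \cite{Teissier}, which is preserved by local analytic automorphisms. By (b), its strata are locally products over $S$ away from $Z$. There they submerse onto $S$ and induce Whitney stratifications of the fibers.

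Fix $s_0$, and embed $Q$ in $\mathbb{P}^m\times S$ after shrinking $S$. By (c), a general linear subspace $\Lambda$ of codimension $e-k-1$ misses $Z_{s_0}$ and is transverse to the strata of $Q_{s_0}\setminus Z$. By properness and Whitney's condition (a), both properties persist for $s$ near $s_0$. Let $O$ be any contractible open set in such a neighborhood, and put $Y'=Y_O\cap(\Lambda\times O)\subset Y^\circ$. Thom's first isotopy lemma shows that $Y'\to O$ is a fiber bundle. By Proposition \ref{proplef}, the inclusions of $Y'_s$ in $Y_s$ and in $Y_s^\circ$ are $(k+1)$-connected. This proves (1).

Let $\Pi$ be the space of paths in $Y^\circ_O$ which stay in one fiber and end in $Y'$. It deformation retracts to $Y'$. Evaluation at the initial point is a microfibration $\Pi\to Y_O^\circ$. Indeed, $Y_O^\circ$ and its submanifold $Y'$ both submerse onto $O$, so fiberwise tubular neighborhoods allow us to move a compact family of paths to nearby fibers and to correct their endpoints. The fibers of $\Pi\to Y^\circ_O$ are homotopy fibers of the maps $Y_s'\to Y_s^\circ$, and hence are $k$-connected. By Proposition \ref{propmicro}, $Y'\to Y_O^\circ$ is $(k+1)$-connected. Since $Y'_s\to Y'$ is a weak equivalence, (2) follows.

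The sets $O$ form a basis of $S$, so $S$ and $Y^\circ$ are the homotopy colimits of the diagrams $O\mapsto O$ and $O\mapsto Y_O^\circ$. Let $F(O)$ be the $k$-th Postnikov truncation of $Y_O^\circ$. By (2), every arrow of the diagram $F$ is a weak equivalence. Hence $F(O)$ is the homotopy fiber of $\operatorname{hocolim}F\to S$, by the lemma underlying Quillen's Theorem B \cite{Quillen}. The map $Y^\circ\to\operatorname{hocolim}F$ is a homotopy colimit of $(k+1)$-connected maps, so it is $(k+1)$-connected. The same then holds on homotopy fibers over $S$. Since $Y_s^\circ\to F(O)$ is a $k$-equivalence, we obtain (3).
\end{proof}

\section{Spaces of holomorphic maps: homotopy groups}

Throughout this section we fix an integer $k\geq0$ and consider only degrees with
\begin{equation}\label{eqlarge}
\delta(d)\geq k+b .
\end{equation}

\subsection{Obstructed quasi-sections}

\begin{defn}
A quasi-section $f$ is \textbf{obstructed} if $H^1(C,\mathcal{T}_f(-4p))\neq0$. Let $Z_d(E)\subset Q_d(E)$ be the set of obstructed quasi-sections. Let $U_d\subset\Bun_G$ be the locus of bundles $E$ with
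\[
\dim Z_d(E)\leq c(d)-(g+3)n-k-2 .
\]
\end{defn}

We will show that $U_d$ is open and contains the trivial bundle. The main estimate concerns maps into Schubert varieties. It holds in all degrees.

\begin{lemma}\label{lemschubert}
For every Schubert cell of $X$ other than the open one, there is an $i\in I$ with the following property. For any degree $d'$, the maps $C\to X$ of degree $d'$ which send the generic point into this cell form a set of dimension at most $c(d')-d'_i+n-1$, if there are any.
\end{lemma}

\begin{proof}
Write the cell as $BwP/P$, with $w$ minimal in its coset and of length $\ell\leq n-1$. Since $ww_P\neq w_0$, there is a simple root $\alpha_i$ with $ww_P(\alpha_i)>0$. As $ww_P$ makes the simple roots of $L$ negative, we have $i\in I$.

Each of our maps lifts uniquely to a map $h:C\to\Sigma_w$ meeting the open orbit. Put $m_j=\deg h^*D_j\geq0$. The bundle $h^*T\Sigma_w$ is generically generated by global sections, so it contains $\mathcal{O}^{\ell}$ with torsion quotient. By Proposition \ref{propBS}, the dimension of the space of lifts at $h$ is at most
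\[
h^0(h^*T\Sigma_w)\leq \ell+\deg h^*T\Sigma_w=\ell+\sum_jm_j\big(1+\langle\rho,\beta_j^\vee\rangle\big).
\]
We also have $c(d')=\sum_j m_j\langle\rho+w_P\rho,\beta_j^\vee\rangle$. Putting $\gamma_j=w_P(\beta_j)$, we obtain
\[
c(d')-\deg h^*T\Sigma_w=\sum_jm_j\big(\langle\rho,\gamma_j^\vee\rangle-1\big).
\]
Minimality of $w$ gives $\beta_j\in R^+\setminus R_L$, so $\gamma_j$ is positive. Moreover $\gamma_j\neq\alpha_i$, because $ww_P(\gamma_j)<0$. Thus $\gamma_j^\vee$ involves a simple coroot other than $\alpha_i^\vee$, and
\[
\langle\rho,\gamma_j^\vee\rangle-1\geq\langle\omega_i,\gamma_j^\vee\rangle=\langle\omega_i,\beta_j^\vee\rangle .
\]
Since $\sum_jm_j\langle\omega_i,\beta_j^\vee\rangle=d_i'$, the lemma follows.
\end{proof}

\begin{prop}\label{propopen}
The obstructed quasi-sections form a closed subset in any family. The locus $U_d$ is open and contains the trivial bundle $E_0$.
\end{prop}

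\begin{proof}
For a point $x$ of $X$ or of $E/P$, let $\mathfrak{u}_x$ be the nilradical of the Lie algebra of its stabilizer. By Serre duality, $f$ is obstructed if and only if there is a nonzero $\varphi\in H^0(C,\ad E\otimes K_C(4p))$ with $\varphi(y)\in\mathfrak{u}_{\bar f(y)}$ for general $y\in C$.

The subvariety $\{(x,\xi)\mid\xi\in\mathfrak{u}_x\}$ of $X\times\mathfrak{g}$ is defined by a $G$-stable system of multihomogeneous equations on $\prod V_i\times\mathfrak{g}$. The condition on $(f,\varphi)$ says that these equations hold identically on $C$, so it is closed. The possible lines $[\varphi]$ form a scheme which is projective over the base of the family. Hence the obstructed locus is closed, and therefore proper over the base. Semicontinuity of fiber dimension shows that $U_d$ is open.

For $E_0$, consider the projection of the set of pairs $(f,[\varphi])$ to the projective space of $\mathfrak{g}\otimes H^0(K_C(4p))$. This projective space has dimension $(g+3)\dim G-1$. The projection is proper and $G$-equivariant. By semicontinuity and Borel's fixed point theorem, its largest fiber dimension is attained at a $B$-fixed point, which has the form $[e_\theta\otimes\eta]$.

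For $f$ in that fiber, $\bar f$ takes values in $\{x\mid e_\theta\in\mathfrak{u}_x\}$. This is a closed $B$-stable subset different from $X$, so it misses the open cell. Fix the degree $\nu$ of the defect and the cell containing the generic value of $\bar f$. By Lemma \ref{lemschubert} and \eqref{eqc}, the corresponding part of the fiber has dimension at most
\[
|\nu|+c(d-\nu)-(d_i-\nu_i)+n-1\leq c(d)-d_i+n-1
\]
for some $i\in I$. Consequently
\[
\dim Z_d(E_0)\leq c(d)-\delta(d)+n+(g+3)\dim G-2 ,
\]
and \eqref{eqlarge} gives $E_0\in U_d$.
\end{proof}

\subsection{Variation of the bundle}

Let $(E_s,\tau_s)$ be a family of bundles with level structure over a smooth variety $S$, and let $J\subset A$ be a linear subspace. We denote by $Q$, $Y$, $Z$ the total spaces of the families $Q_d(E_s)$, $M_d^J(E_s,\tau_s)$, $Z_d(E_s)$.

\begin{lemma}\label{lemproduct}
Near each point of $Q\setminus Z$, the pair $(Q,Y)$ is analytically a product over $S$.
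\end{lemma}

\begin{proof}
Let $f$ be an unobstructed quasi-section for $E=E_{s_0}$. Choose a closed disc $C_1\subset C$ which avoids $p$ and the defect of $f$. Let $C_2$ be the complement of a smaller concentric open disc, and let $C_{12}=C_1\cap C_2$. We use Banach spaces and groups of sections on these sets which are continuous, and holomorphic in the interior. Trivialize $E$ on $C_1$ so that $f$ becomes the constant $x_0$.

For $s$ near $s_0$, the family is isomorphic to the constant family on each of the Stein compact sets $C_1$ and $C_2$, compatibly with the level structure. So $E_s$ is obtained from $E$ by a regluing $\gamma_s:C_{12}\to G$, holomorphic in $s$, with $\gamma_{s_0}=1$. A quasi-section for $E_s$ is a pair $(f_1,f_2)$ of quasi-sections for $E$ over $C_1$ and $C_2$ with $f_2=\gamma_sf_1$ on $C_{12}$.

The sum map
\[
H^0(C_2,\ad E(-4p))\oplus H^0(C_1,\mathfrak{g})\longrightarrow H^0(C_{12},\mathfrak{g})
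\]
is Fredholm, with cokernel $H^1(C,\ad E(-4p))$. The quotient of this cokernel by the image of $H^0(C_{12},\mathfrak{p})$ is $H^1(C,\mathcal{T}_f(-4p))=0$. Hence some finite-dimensional subspace $\Xi\subset H^0(C_{12},\mathfrak{p})$ is complementary to the image of the sum map.

Using our chart, write a map $C_{12}\to X$ close to $x_0$ as $hx_0$, where $h$ takes values in the unipotent radical opposite to $P$. Consider the equation
\begin{equation}\label{eqfactor}
\gamma_s=u\cdot h\exp(\xi)h^{-1}\cdot v .
\end{equation}
Here $u$ is an automorphism of $E|_{C_2}$ which is trivial on $4p$, $\xi\in\Xi$, and $v:C_1\to G$. At $h=1$, the derivative of the right side in $(u,\xi,v)$ at $(1,0,1)$ is surjective with finite-dimensional kernel. Restrict to a complement of the kernel. The implicit function theorem gives a solution which is holomorphic in $(s,h)$ near $(s_0,1)$ and equals $(1,0,1)$ for $s=s_0$.

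Now let $f'\in Q_d(E)$ be close to $f$, and write $f'|_{C_{12}}=hx_0$. Since $h\exp(\xi)h^{-1}$ fixes $hx_0$, equation \eqref{eqfactor} shows that $(v^{-1}f',uf')$ is a quasi-section for $E_s$.

This construction can be inverted. The map $hx_0\mapsto u(s,h)hx_0$ is the identity for $s=s_0$, so it is locally invertible for nearby $s$. Given a quasi-section $(f_1,f_2)$ for $E_s$ close to $f$, solve $u(s,h)hx_0=f_2|_{C_{12}}$ for $h$. Then $vf_1$ and $u^{-1}f_2$ both equal $hx_0$ on $C_{12}$, and they glue to a quasi-section for $E$.

Both constructions apply to families over analytic spaces. They therefore give a local isomorphism $Q_d(E)\times S\cong Q$ over $S$. It preserves defect divisors and jets at $p$, so it preserves $Y$.
\end{proof}

\begin{prop}\label{propbundle}${}$
\begin{enumerate}
\item If $E_s\in U_d$ for all $s$, then $(Q,Y,Z)$ satisfies the assumptions of Lemma \ref{lemfib}, with $e=e_J$.
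\item If $E\in U_d$, then $M_d^J(E,\tau)\subset M_d^*(E,\tau)$ is a $k$-equivalence for every $J$.
\item If $M_d^*(E,\tau)\subset\Gamma_d^*(E,\tau)$ is a $k$-equivalence for one pair $(E,\tau)$ with $E\in U_d$, then it is a $k$-equivalence for every such pair.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Assumption (b) is Lemma \ref{lemproduct}, and (c) follows from the definition of $U_d$. By deformation theory, $Y^\circ\to S$ is smooth of relative dimension $e_J$. Near any section $f$, the scheme of sections of $E_s/P$ is cut out by $h^1(\mathcal{T}_f)$ equations in a smooth germ of dimension $h^0(\mathcal{T}_f)$. The jet condition adds $4n-\dim J$ equations. So every component of $Y_s$ has dimension at least $e_J$, and none lies in $Z_s$. Thus $Y_s$ is a local complete intersection of pure dimension $e_J$.

(2) Take $S=J$. Keep $E$ fixed, and for $j\in J$ change the level structure by the unipotent element $\exp(j)$, so that the jet $j$ becomes the zero jet. The family of the spaces $M_d^{0}$ for these level structures is the jet map $M_d^J(E,\tau)\to J$. Since $J$ is contractible, Lemma \ref{lemfib} (3) shows that $M_d^0(E,\tau)^\circ\subset M_d^J(E,\tau)^\circ$ is a $k$-equivalence. By Lemma \ref{lemfib} (1), applied over a point, so is $M_d^J(E,\tau)^\circ\subset M_d^J(E,\tau)$. The same holds with $A$ in place of $J$, and (2) follows.

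(3) Take $J=A$ and any family as in (1). The spaces $\Gamma_d^*(E_s,\tau_s)$ form a fiber bundle over $S$, which receives a map from $Y$. By Lemma \ref{lemfib} (1) and (2), the property in question is locally constant in $s$. We apply this to smooth charts of the stack of pairs $(E,\tau)$ with $E\in U_d$. That stack is irreducible, so (3) follows.
\end{proof}

We call $d$ \textit{stable} if the inclusions in part (3) are $k$-equivalences.

\subsection{Variation of the degree}

\begin{prop}\label{propdegree}
For $i\in I$, the degree $d$ is stable if and only if $d+\epsilon_i$ is stable.
\end{prop}

\begin{proof}
Put $\mu=\alpha_i^\vee$. Let $\tau$ be a trivialization of $E$ on a disc around $p$. Define $(E',\tau')$ by keeping $E$ on $C\setminus\{p\}$ and declaring $\tau'=\tau\circ z^{\mu}$ to be a trivialization across $p$. A section with coordinates $(x_\alpha)$ for $\tau$ has coordinates
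\begin{equation}\label{eqmod}
x'_\alpha=z^{\langle\alpha,\mu\rangle}x_\alpha
\end{equation}
for $\tau'$.

The isomorphism class of $E'$ depends only on a finite jet of $\tau$. Thus $E$ and $E'$ define two surjective morphisms to $\Bun_G$ from one irreducible stack, namely that of bundles trivialized to a high order at $p$. By Proposition \ref{propopen}, we can choose $(E,\tau)$ with $E\in U_d$ and $E'\in U_{d+\epsilon_i}$.

We first compare continuous sections. Let $\Gamma$ and $\Gamma'$ be the spaces of based continuous sections of $E/P$ and $E'/P$, of all degrees. Let $\Gamma^\flat\subset\Gamma\times\Gamma'$ consist of the pairs which agree on $C\setminus\{p\}$. All three spaces contain the space $\Gamma^0$ of sections equal to $x_0$ on a fixed small closed disc around $p$.

These three inclusions are weak equivalences. Indeed, a compact family of sections takes values in our chart near $p$. Multiplying the coordinates by real cutoff functions deforms it to a family equal to $x_0$ on some smaller disc. This deformation commutes with \eqref{eqmod} and fixes $\Gamma^0$. A radial isotopy then enlarges the smaller disc to the fixed one, while keeping $\Gamma^0$ inside itself. Hence both projections from $\Gamma^\flat$ are weak equivalences.

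The change of trivialization multiplies the highest weight vector of $V_j$ by $z^{-\langle\omega_j,\mu\rangle}$. So the degree for $E'$ exceeds the degree for $E$ by $\epsilon_i$ on $\Gamma^0$, and hence on $\Gamma^\flat$. Let $\Gamma_d^\flat$ be the part of degree $d$ for $E$.

Next we compare holomorphic sections. Put
\[
a_\alpha=1+\max(0,-\langle\alpha,\mu\rangle),\qquad a'_\alpha=1+\max(0,\langle\alpha,\mu\rangle).
\]
These integers lie between $1$ and $4$. So the conditions $z^{a_\alpha}\mid x_\alpha$ and $z^{a'_\alpha}\mid x'_\alpha$ define linear subspaces $J$ and $J'$ of $A$. The two sets of conditions correspond under \eqref{eqmod}, and we obtain a commutative diagram
\[
\begin{array}{ccccc}
M_d^*(E,\tau)&\longleftarrow& M_d^J(E,\tau)\cong M_{d+\epsilon_i}^{J'}(E',\tau')&\longrightarrow& M^*_{d+\epsilon_i}(E',\tau')\\
\downarrow&&\downarrow&&\downarrow\\
\Gamma^*_d(E,\tau)&\longleftarrow&\Gamma_d^\flat&\longrightarrow&\Gamma^*_{d+\epsilon_i}(E',\tau').
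\end{array}
\]
The upper arrows are $k$-equivalences by Proposition \ref{propbundle} (2). Thus the left vertical arrow is a $k$-equivalence if and only if the right one is.
\end{proof}

\subsection{Large degrees}

Let $\lambda=\sum_{\alpha\in R^+\setminus R_L}\alpha^\vee$. This cocharacter is central in $L$, and $\langle\alpha,\lambda\rangle>0$ for all $\alpha\in R^+\setminus R_L$. We also write $\lambda$ for the degree $(\langle\omega_i,\lambda\rangle)_{i\in I}$, whose entries are positive.

\begin{lemma}\label{lemlarge}
Fix $d$ and $N$. For all sufficiently large integers $t$, the stack of pairs $(E,f)$ with $f\in Z_{d+t\lambda}(E)$ has dimension at most $\dim\Bun_P^{d+t\lambda}-N$.
\end{lemma}

\begin{proof}
The pairs $(E,f)$ with defect of degree $\nu$ are parametrized by the stack $\Bun_P^{d+t\lambda-\nu}\times\prod\operatorname{Sym}^{\nu_i}C$. By \eqref{eqc} and Proposition \ref{propbun} (3), its dimension is at most $\dim\Bun_P^{d+t\lambda}-|\nu|$. So only the finitely many $\nu$ with $|\nu|<N$ matter. For each of them it suffices to show that the obstructed locus in $\Bun_P^{d+t\lambda-\nu}$ has codimension at least $N$.

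Choose an open substack $\Omega\subset\Bun_L^{d-\nu}$ of finite type whose complement has codimension at least $N$. Modification at $p$ by the central cocharacter $t\lambda$ identifies $\Bun_L^{d-\nu}$ with $\Bun_L^{d+t\lambda-\nu}$. Let $\Omega_t$ be the image of $\Omega$.

The module $\mathfrak{g}/\mathfrak{p}$ has a $P$-stable filtration whose quotients are irreducible $L$-modules. On the vector bundle associated to a quotient having $-\alpha$ as a weight, the modification is the twist by $\mathcal{O}(t\langle\alpha,\lambda\rangle p)$. Since $\Omega$ is a bounded family, Serre vanishing shows that, for large $t$, every $P$-bundle lying over $\Omega_t$ is unobstructed. As $\Bun_P\to\Bun_L$ is smooth, the remaining $P$-bundles have codimension at least $N$.
\end{proof}

\begin{prop}\label{proplarge}
For all sufficiently large $t$, the degree $d'=d+t\lambda$ is stable.
\end{prop}

\begin{proof}
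Apply Lemma \ref{lemlarge} with $N=(k+3)+(4n+k+2)$. For $E\notin U_{d'}$ we have
\[
\dim Z_{d'}(E)>c(d')+(1-g)n-(4n+k+2).
\]
Hence the complement of $U_{d'}$ has codimension at least $k+3$. Choose an open substack $U\subset U_{d'}$ of finite type whose complement in $\Bun_G$ still has codimension at least $k+3$.

The morphism $\Bun_P^{d'}\to\Bun_G$ is smooth at unobstructed sections. So the unobstructed sections lying over $U$ form an open substack of $\Bun_P^{d'}$ whose complement also has codimension at least $k+3$. Both of these open inclusions are therefore $(k+2)$-connected, and they remain so after adding level structures.

By Proposition \ref{propbun} (2), a finite-dimensional Borel construction gives a smooth variety $S$ with a smooth, $(k+2)$-connected fibration over the stack of pairs $(E,\tau)$ with $E\in U$. Let $Y\to S$ be the family of the spaces $M^*_{d'}(E_s,\tau_s)$. Level structures extending a given trivialization at $p$ form an affine space. Hence Proposition \ref{propbun} (1) gives a homotopy commutative square
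\[
\begin{array}{ccc}
Y^\circ&\longrightarrow&\Map^*_{d'}(C,BP)\\
\downarrow&&\downarrow\\
S&\longrightarrow&\Map^*(C,BG)
\end{array}
\]
whose horizontal arrows are $(k+2)$-connected. The induced map of vertical homotopy fibers is a $k$-equivalence.

The homotopy fiber on the right is the space of based continuous reductions of $E_s$ to $P$ of degree $d'$, that is, $\Gamma^*_{d'}(E_s,\tau_s)$. The resulting map $Y^\circ_s\to\Gamma^*_{d'}(E_s,\tau_s)$ is the inclusion. By Lemma \ref{lemfib} (3) it is a $k$-equivalence. By Lemma \ref{lemfib} (1), so is $Y_s\to\Gamma^*_{d'}(E_s,\tau_s)$.
\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
Take $k=\delta(d)-b$. We pass from $d$ to $d+t\lambda$ by adding vectors $\epsilon_i$, and all intermediate degrees satisfy \eqref{eqlarge}. So $d$ is stable, by Propositions \ref{propdegree} and \ref{proplarge}. Since the trivial bundle lies in $U_d$, the inclusion $\Hol_d^*(C,X)\subset\Map_d^*(C,X)$ is a $k$-equivalence.

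Evaluation at $p$ is $G$-equivariant. It therefore makes $\Hol_d(C,X)$ and $\Map_d(C,X)$ into fiber bundles over the simply connected space $X$, whose fibers are the spaces of based maps. The statement for free maps follows from the five lemma.
\end{proof}

\section{Spaces of holomorphic maps: irreducibility}

\subsection{Irreducibility in large degrees}

\begin{proof}[Proof of part (2) of the Main Theorem]
Put $e=c(d)+(1-g)n$, and apply Proposition \ref{propopen} with $k=0$. It shows that $\Hol_d(C,X)$ is smooth of dimension $e$ outside a closed subset of dimension at most $e-2$. Locally, this scheme is cut out by some number $r$ of equations in a smooth germ of dimension $e+r$. Hence it is a local complete intersection of pure dimension $e$, and it is normal by Serre's criterion.

Since $X$ is simply connected, $\Map_d(C,X)$ is nonempty and connected. By part (1), so is $\Hol_d(C,X)$. A connected normal scheme of finite type is irreducible.
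\end{proof}

\subsection{Reducible spaces of maps}

Let $X$ be the variety of flags $F_{j-1}\subset F_{j+1}\subset\mathbb{C}^{2j}$, where $j\geq3$. Here $\dim G=4j^2-1$, $n=j^2+2j-3$, and $c(a,a)=2(j+1)a$.

\begin{thm}\label{thmreducible}
Let $C$ be any curve of genus $g\geq1$. If
\[
(g+1)(j-1)\leq a\leq \frac{g(j^2-1)}{2},
\]
then $\Hol_{(a,a)}(C,X)$ has a component of the expected dimension and a component of larger dimension.
\end{thm}

\begin{proof}
A general line bundle of degree at least $g+1$ has $H^1=0$ and is generated by two sections. Choose such line bundles $\mathcal{M}_1,\ldots,\mathcal{M}_{j-1}$ whose degrees sum to $a$. Write $\mathbb{C}^{2j}=W_0\oplus\cdots\oplus W_{j-1}$ with $\dim W_l=2$, and embed $\mathcal{M}_l^{-1}$ as a subbundle of $W_l\otimes\mathcal{O}$. The subbundles
\[
F_{j-1}=\bigoplus_{l\geq1}\mathcal{M}_l^{-1},\qquad F_{j+1}=F_{j-1}\oplus (W_0\otimes\mathcal{O})
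\]
define a map $f$ of degree $(a,a)$. The bundle $f^*TX$ is filtered by line bundles of the forms $\mathcal{M}_l$ and $\mathcal{M}_l\otimes\mathcal{M}_{l'}$, so $H^1(f^*TX)=0$. Thus $f$ lies on a component of the expected dimension
\[
e=2(j+1)a+(1-g)(j^2+2j-3).
\]

For a $j$-dimensional subspace $W\subset\mathbb{C}^{2j}$, the flags with $F_{j-1}\subset W\subset F_{j+1}$ form a copy of $\mathbb{P}^{j-1}\times\mathbb{P}^{j-1}$. Maps of degree $(a,a)$ to it exist because $a\geq g+1$, and they form a space of dimension at least $2ja+(1-g)(2j-2)$. Such a map determines $W$, which is the span of the moving subspaces $F_{j-1}$. As $W$ varies in a Grassmannian of dimension $j^2$, we obtain a family of dimension at least
\[
j^2+2ja+(1-g)(2j-2)=e+g(j^2-1)+1-2a>e .\qedhere
\]
\end{proof}

The upper limit for $a$ equals $g(\dim G-3)/8$, whereas $b<2(g+4)\dim G$ for every flag variety. So for $g\geq1$ the best threshold for irreducibility which depends only on $g$ and $G$ is determined up to an absolute constant factor for the groups $SL(2j)$, $j\geq 3$.

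\subsection{Remarks}

For $C=X=\mathbb{P}^1$, the space $\Hol_d^*(C,X)$ is stably the wedge of the first $d$ Snaith summands of $\Omega^2S^3$, by \cite{CCMM}. The next summand has nonzero mod $2$ homology in degree $d+1$. Hence the inclusion into $\Map_d^*(C,X)$ is not $(d+1)$-connected, and no bound valid for all flag varieties can have a coefficient of $\delta(d)$ larger than $1$.

We do not claim that our range is the exact one for each individual $X$. Larger coefficients occur for higher-dimensional projective spaces \cite{Segal}, and we have not tried to minimize the numerical constants in $b$.

Finally, the trivial bundle plays no special role after Proposition \ref{propopen}. Under \eqref{eqlarge}, the inclusion $M^*_d(E,\tau)\subset\Gamma_d^*(E,\tau)$ is a $k$-equivalence for every $E\in U_d$, and in particular for a general $G$-bundle on $C$.

\begin{thebibliography}{99}

\bibitem{AB} M.F. Atiyah, R. Bott, \textit{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983), 523--615.

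\bibitem{BHMM} C.P. Boyer, J.C. Hurtubise, B.M. Mann and R.J. Milgram, \textit{The topology of the space of rational maps into generalized flag manifolds}, Acta Math. 173 (1994), 61--101.

\bibitem{BG} A. Braverman, D. Gaitsgory, \textit{Geometric Eisenstein series}, Invent. Math. 150 (2002), 287--384.

\bibitem{BK} M. Brion, S. Kumar, \textit{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, Boston, 2005.

\bibitem{Brug} A. Brugui\`eres, \textit{The scheme of morphisms from an elliptic curve to a Grassmannian}, Compositio Math. 63 (1987), 15--40.

\bibitem{Campbell} J. Campbell, \textit{A resolution of singularities for the Drinfeld compactification by stable maps}, J. Algebraic Geom. 28 (2019), 153--167.

\bibitem{CCMM} F.R. Cohen, R.L. Cohen, B.M. Mann and R.J. Milgram, \textit{The topology of rational functions and divisors of surfaces}, Acta Math. 166 (1991), 163--221.

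\bibitem{CJS} R.L. Cohen, J.D.S. Jones and G.B. Segal, \textit{Stability for holomorphic spheres and Morse theory}, Contemp. Math. 258, Amer. Math. Soc., Providence, RI, 2000, 87--106.

\bibitem{GRW} S. Galatius, O. Randal-Williams, \textit{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. 31 (2018), 215--264.

\bibitem{GM} M. Goresky, R. MacPherson, \textit{Stratified Morse theory}, Ergeb. Math. Grenzgeb. (3) 14, Springer-Verlag, Berlin, 1988.

\bibitem{Guest} M.A. Guest, \textit{Topology of the space of absolute minima of the energy functional}, Amer. J. Math. 106 (1984), 21--42.

\bibitem{Hurt} J.C. Hurtubise, \textit{Holomorphic maps of a Riemann surface into a flag manifold}, J. Differential Geom. 43 (1996), 99--118.

\bibitem{KP} B. Kim, R. Pandharipande, \textit{The connectedness of the moduli space of maps to homogeneous spaces}, Symplectic geometry and mirror symmetry (Seoul, 2000), World Scientific, 2001, 187--201.

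\bibitem{Kirwan} F. Kirwan, \textit{On spaces of maps from Riemann surfaces to Grassmannians and applications to the cohomology of moduli of vector bundles}, Ark. Mat. 24 (1986), 221--275.

\bibitem{MM} B.M. Mann, R.J. Milgram, \textit{Some spaces of holomorphic maps to complex Grassmann manifolds}, J. Differential Geom. 33 (1991), 301--324.

\bibitem{PP} B. Pasquier, N. Perrin, \textit{Elliptic curves on some homogeneous spaces}, Doc. Math. 18 (2013), 679--706.

\bibitem{Quillen} D. Quillen, \textit{Higher algebraic $K$-theory. I}, Lecture Notes in Math. 341, Springer-Verlag, Berlin, 1973, 85--147.

\bibitem{Segal} G. Segal, \textit{The topology of spaces of rational functions}, Acta Math. 143 (1979), 39--72.

\bibitem{Teissier} B. Teissier, \textit{Vari\'et\'es polaires II: multiplicit\'es polaires, sections planes, et conditions de Whitney}, Lecture Notes in Math. 961, Springer-Verlag, Berlin, 1982, 314--491.

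\bibitem{Thomsen} J.F. Thomsen, \textit{Irreducibility of $\overline{M}_{0,n}(G/P,\beta)$}, Internat. J. Math. 9 (1998), 367--376.

\end{thebibliography}
\end{document}
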